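\documentclass[12pt]{amsart}
\usepackage[text={430pt,650pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\dist}{dist}
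\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\med}{med}

\begin{document}

\title[Subdiffusive fluctuations without convexity]{Subdiffusive fluctuations for nonconvex viscous Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider uniformly elliptic Hamilton-Jacobi equations with a positively homogeneous, possibly nonconvex Hamiltonian, in an isotropic medium of finite range generated by Gaussian white noise. In every dimension $d\geq2$, we prove that solutions with affine initial data homogenize at the rate $\ep^{5/9}$, up to a logarithmic factor. The main estimate says that a flat front arrives at distance $t$ within $t^{4/9+o(1)}$ of its homogenized arrival time. This improves the central limit scale by an explicit power. The proof uses no geodesics, subadditivity or correlation inequalities.
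\end{abstract}

\keywords{stochastic homogenization, nonconvex Hamilton-Jacobi equation, fluctuation exponent, error estimate}
\subjclass[2020]{35B27, 35F21, 60K35, 60H07}
\maketitle

\section{Introduction}

\subsection{Motivation and informal summary of results}
This paper concerns the size of the homogenization error for
\begin{equation}\label{e.pde}
\partial_t u^\ep-\ep\tr\Big(A\Big(\frac x\ep\Big)D^2u^\ep\Big)+H\Big(Du^\ep,\frac x\ep\Big)=0\quad\mbox{in }\Rd\times(0,\infty).
\end{equation}
The coefficients are random, and $H$ is positively homogeneous in the gradient. Neither $H$ nor its sublevel sets need be convex.

Armstrong and Cardaliaguet~\cite{AC} proved that such equations homogenize under a finite range of dependence. Their central estimate concerns the time at which an initially flat front reaches a point at distance~$t$. They showed that it fluctuates by at most $t^{1/2}$, which corresponds to an error $\ep^{1/2}$ for affine data. They expected the true error to be polynomially smaller: of order $\ep^{2/3}$ in the plane, in accordance with KPZ scaling.

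The scale $t^{1/2}$ is what one gets by treating each layer of the medium as an independent source of error. Improving it by a power is hard even in first-passage percolation, where the question goes back to Kesten~\cite{K} and was answered for an isotropic model only in 2026~\cite{BSS}. The methods used there rest on geodesics. A nonconvex equation describes a two-player game, and it has no geodesics.

We obtain a power improvement without convexity. For isotropic media generated by white noise, the arrival time is within $t^{4/9+o(1)}$ of its homogenized value. The error in~\eqref{e.pde} for affine data is therefore at most $\ep^{5/9+o(1)}$.

The proof has three parts. First, we differentiate the covariance of two arrival times along a symmetry of the problem. The derivative is an \emph{antisymmetric} pairing of two Green functions of the linearized equation. We show that this pairing is at most polylogarithmic in every realization of the medium, although each Green function has mass of order $t$. Increments along a flat front are consequently at most diffusive, up to logarithms.

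Second, we start the front from a cylinder of radius $R$ and use its rotational symmetry. The variance is then controlled by the lateral displacement of the linearized diffusion. That displacement is in turn controlled by the derivative of the arrival time in $R$. This gives a sharp threshold inequality: the fluctuations are at most about $R^{1/3}$, plus the delay caused by the curvature of the cylinder.

Third, we bound this delay. We cut a flat medium into slabs and wrap each one around the cylinder. The slabs are slightly strained, and they slip against each other. The diffusive bound from the first part controls the cost of the slip. At $R=t^{4/3}$ all the errors balance, at the value $t^{4/9}$.

The result has limits. We do not reach the predicted rate $\ep^{2/3}$. We also use uniform ellipticity in an essential way, so first-order equations and forced mean curvature motion, both treated in~\cite{AC}, are not covered.

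\subsection{Precise assumptions and statement of the error estimate}
Fix $d\geq2$, $p>1$ and a finite-dimensional Euclidean space $E$. Let $W$ be an $E$-valued white noise on $\Rd$, that is, an isonormal Gaussian process on $\fH:=L^2(\Rd;E)$. Let $\varphi,\zeta\in C_c^\infty(B_{1/4})$ be radial, and let $\Theta\in C^1(E;E)$ be bounded with bounded derivative. We set
\begin{equation}\label{e.medium}
Y:=\varphi*W,\quad \eta:=\zeta*\Theta(Y),\quad A(x):=\mathsf A(\eta(x)),\quad H(\xi,x):=\mathsf H(\xi,\eta(x)).
\end{equation}
Here $\mathsf A$ is a $C^1$ map from $E$ to the positive definite symmetric matrices, and $\mathsf H\in C^1(\Rd\times E)$ satisfies
\begin{equation}\label{e.hom}
\mathsf H(s\xi,v)=s^p\,\mathsf H(\xi,v)>0\qquad\mbox{for } s>0,\ \xi\neq0,\ v\in E.
\end{equation}
We assume that the law is isotropic, in the following sense. There is a continuous orthogonal representation $\Pi$ of $SO(d)$ on $E$ such that, for every $Q\in SO(d)$,
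\begin{equation}\label{e.iso}
\begin{gathered}
\Theta(\Pi(Q)v)=\Pi(Q)\Theta(v),\qquad \mathsf A(\Pi(Q)v)=Q\mathsf A(v)Q^T,\\
\mathsf H(Q\xi,\Pi(Q)v)=\mathsf H(\xi,v).
\end{gathered}
\end{equation}
The disorder need not be small, and the coefficients need not be monotone in the noise.

The field $\eta$ and its derivatives obey deterministic bounds. It is stationary and has unit range of dependence. The hypotheses of~\cite{AC} therefore hold (see Example~1 there), and~\eqref{e.pde} has an effective Hamiltonian $\overline H$.

\begin{theorem}\label{t.rate}
Assume~\eqref{e.medium}--\eqref{e.iso}. Let $\xi\in\Rd$, and let $u^\ep$ be the Lipschitz solution of~\eqref{e.pde} with $u^\ep(x,0)=\xi\cdot x$. There is a constant $C$, depending only on $\xi$ and the objects fixed above, such that for every $\ep\in(0,\frac12]$,
\[
\P\bigg[\sup_{(x,t)\in B_1\times[0,1]}\big|u^\ep(x,t)-\xi\cdot x+t\overline H(\xi)\big|>C\ep^{\frac59}|\log\ep|^{2d+8}\bigg]\leq C\exp\Big(-\frac{|\log\ep|^2}{C}\Big).
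\]
\end{theorem}

The theorem follows from the estimate on arrival times in Theorem~\ref{t.main}.

\subsection{Examples}
\begin{example}[Randomly oriented nonconvex Hamiltonians]
Take $E=\Rd$, $\Pi(Q)=Q$, $\mathsf A=I_d$ and $\int\varphi=\int\zeta=1$. Set
\[
\Theta(v)=\frac{\beta v}{\sqrt{1+|v|^2}},\qquad \mathsf H(\xi,v)=|\xi|^p\Big(2+\cos\frac{v\cdot\xi}{|\xi|}\Big).
\]
The sublevel sets of $\mathsf H(\cdot,v)$ are nonconvex when $|v|^2>3p$, as one sees from their curvature at $\xi\perp v$. If $\beta^2>3p$, this occurs on a set of positive density.
\end{example}

\begin{example}[Scalar media]
Take $E=\R$ with the trivial representation. The theorem applies to $A=a_1(\eta)I_d$ and $H=a_2(\eta)|\xi|^p$, for any positive $C^1$ functions $a_1,a_2$. These are viscous counterparts of Riemannian first-passage percolation.
\end{example}

\subsection{Brief review of the literature}
Quantitative homogenization of convex Hamilton-Jacobi equations was developed in~\cite{ACS,AC2}, and extended to homogeneous nonconvex equations in~\cite{AC}. Ergodicity alone does not give homogenization in the nonconvex case~\cite{Z,FS,FFZ}. Under a finite range of dependence, later positive results treat star-shaped Hamiltonians~\cite{FS}, oriented differential games~\cite{DSZ} and curvature flows through obstacles~\cite{FI}. None of these fluctuation estimates goes below the square-root scale. For instance, \cite{DSZ} gives the rate $(\ep|\log\ep|)^{1/2}$ for affine data.

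Hypercontractivity saves a logarithm in first-passage percolation~\cite{BKS}, in certain convex Hamilton-Jacobi equations~\cite{MN} and in some monotone growth models~\cite{Ch}. Basu, Sidoravicius and Sly~\cite{BSS} saved a small power for planar isotropic Riemannian first-passage percolation, in media similar to~\eqref{e.medium}; see also Armstrong and Bou-Rabee~\cite{ABR}. The recent paper~\cite{Lat} gives fluctuation bounds for a class of lattice growth models. It also reports preprints of Armstrong and of Bou-Rabee, Yang and Zhang which announce convergence to the directed landscape for certain planar first- and last-passage models. I have not compared the methods of these recent works with the one used here. I know of no earlier power improvement for a nonconvex Hamilton-Jacobi equation.

Several ideas in the proof come from elsewhere. Gu and Quastel~\cite{GQ} studied the covariance between the height and the slope of the KPZ equation by Gaussian integration by parts and a cancellation between two polymer paths. Theirs is the closest precedent I know for the first part of our argument. Cancellation by exchanging paths that meet goes back to Karlin and McGregor~\cite{KM}. Gu and Komorowski~\cite{GK} used integration by parts to relate the variance of the stationary KPZ equation to the displacement of the polymer endpoint. The linearized diffusion underlies Evans's adjoint method~\cite{Ev} and Chatterjee's random walk representation~\cite{Ch}. Our barrier in the appendix and our treatment of the bias adapt arguments of~\cite{AC}.

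\subsection{Notation}
Constants $C,c>0$ depend only on the objects in~\eqref{e.medium}--\eqref{e.iso} and on the level $\mu$ fixed below. We write $\langle x\rangle:=(1+|x|^2)^{1/2}$ and
\[
\cN[v]:=-\tr(A(x)D^2v)+H(Dv,x).
\]
By~\eqref{e.hom},
\begin{equation}\label{e.scale}
\cN[\lambda v]\geq\lambda\cN[v]\ \mbox{ if }\lambda\geq1,\qquad \cN[\lambda v]\leq\lambda\cN[v]\ \mbox{ if }0<\lambda\leq1.
\end{equation}
The norm of a signed measure is its total variation. Given a large parameter $t$, a quantity is \emph{negligible} if it is at most $C\exp(-c\log^2t)$. An event holds \emph{with high probability} if its complement has negligible probability. Intersections of polynomially many such events still hold with high probability.

\subsection{Outline of the paper}
Section~\ref{s.overview} reduces the theorem to three propositions. Section~\ref{s.green} proves the deterministic estimate on Green functions. Section~\ref{s.symmetry} uses it to prove the first two propositions, and Section~\ref{s.bending} proves the third. The appendix collects the facts we need about the metric problem.

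\section{Overview of the proof of Theorem~\ref{t.rate}}\label{s.overview}

\subsection{Statement of the main result}
Fix $\mu>0$. For a closed target set $S$, let $m(\cdot,S)$ be the nonnegative Lipschitz solution of the metric problem
\begin{equation}\label{e.metric}
\cN[m]=\mu\ \mbox{ in }\Rd\setminus S,\qquad m=0\ \mbox{ on }S.
\end{equation}
Up to rigid motions, we use only the targets
\[
S_\infty:=\{x_d\leq0\}\quad\mbox{and}\quad S_R:=\{x_1^2+(x_d+R)^2\leq R^2\},\quad R\geq1.
\]
All these solutions have a common deterministic Lipschitz constant $K$, which we take to be a positive integer (see Appendix~\ref{s.app}).

By~\cite[Proposition 2.2]{AC}, $m(te_d,S_\infty)/t$ converges in probability to a constant $\overline m_\mu$. By isotropy, the same constant appears in every direction. The definition of $\overline H$ in~\cite{AC}, together with Lemma~4.7 there, gives $\overline m_\mu=|\xi|$ whenever $\mu=\overline H(\xi)>0$.

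\begin{theorem}\label{t.main}
Set $\Delta(t):=t^{4/9}\log^{2d+8}t$. For every $t\geq2$,
\[
\P\big[\,|m(te_d,S_\infty)-\overline m_\mu t|>C\Delta(t)\big]\leq C\exp(-c\log^2t).
\]
In particular, $\Var[m(te_d,S_\infty)]\leq Ct^{8/9}\log^{4d+16}t$.
\end{theorem}

\subsection{Ingredients in the proof of Theorem~\ref{t.main}}
We may assume that $t$ is large. Write
\[
\ell:=\lceil\log^2t\rceil,\qquad F_R:=m(te_d,S_R)\quad\mbox{for }R\in[1,\infty].
\]
The sets $S_R$ increase with $R$, so $F_R$ is nonincreasing in $R$.

The first ingredient says that increments along a flat front are at most diffusive.

\begin{proposition}\label{p.increments}
With high probability, for all $x,y\in B_{t^2}$ with $0\leq x_d=y_d\leq 2t$,
\[
|m(x,S_\infty)-m(y,S_\infty)|\leq\ell^d(1+|x-y|)^{1/2}.
\]
\end{proposition}

The second says that $F_\infty$ rarely exceeds an \emph{independent} copy of $F_R$ by much more than $R^{1/3}$.

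\begin{proposition}\label{p.threshold}
If $\ell t\leq R\leq t^2$, then, uniformly in $a\in\R$, the product
\[
\P[F_R\leq a]\ \P\big[F_\infty>a+\ell^{d+4}R^{1/3}\big]
\]
is negligible.
\end{proposition}

The third bounds the delay caused by curvature. Its proof uses Proposition~\ref{p.increments}.

\begin{proposition}\label{p.bending}
Let $R=t^{4/3}$. There is a coupling of $F_R$ with a copy $\tilde F_\infty$ of $F_\infty$ such that, with high probability,
\[
F_R\leq\tilde F_\infty+C\ell^{d+1}t^{4/9}.
\]
\end{proposition}

\subsection{Proof of Theorems~\ref{t.rate} and~\ref{t.main}}

\begin{proof}[Proof of Theorem~\ref{t.main}]
\emph{Step 1.} The fluctuations. Propositions~\ref{p.threshold} and~\ref{p.bending} show that
\[
\P[F_\infty\leq a]\ \P[F_\infty>a+C\Delta(t)]
\]
is negligible, uniformly in $a$. Let $\med(t)$ be a median of $F_\infty$. Taking $a=\med(t)$ and then $a=\med(t)-C\Delta(t)-1$, we find that
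\begin{equation}\label{e.median}
|m(te_d,S_\infty)-\med(t)|\leq C\Delta(t)\quad\mbox{with high probability.}
\end{equation}

\emph{Step 2.} The bias. Let $m_1:=m(\cdot,S_\infty)$ and $m_2:=m(\cdot,S_\infty+te_d)$. Apply~\eqref{e.median} on a unit grid, using stationarity and the Lipschitz bound. With high probability, $|m_1-\med(t)|\leq C\Delta(t)$ on $\{x_d=t\}\cap B_{t^2}$, where $m_2$ vanishes. Lemma~\ref{l.local}, applied in both directions with $r=Ct$, then gives
\[
|m_1(2te_d)-m_2(2te_d)-\med(t)|\leq C\Delta(t).
\]
The variable $m_2(2te_d)$ has the same law as $m_1(te_d)$. Using~\eqref{e.median} at $t$ and at $2t$, we conclude that $|\med(2t)-2\med(t)|\leq C\Delta(t)$. Since $\med(s)/s\to\overline m_\mu$,
\[
|\med(t)-\overline m_\mu t|\leq C\sum_{j\geq0}2^{-j}\Delta(2^jt)\leq C\Delta(t).
\]
The variance bound follows because $0\leq F_\infty\leq Kt$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rate}]
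The case $\xi=0$ is trivial. Otherwise take $\mu=\overline H(\xi)$. By isotropy we may assume $\xi=\overline m_\mu e_d$. Put $n:=1/\ep$ and $u(x,t):=nu^\ep(x/n,t/n)$, so that $\partial_tu+\cN[u]=0$. Comparison with affine functions gives $|u-\xi\cdot x+\mu t|\leq Ct$.

Let $r:=C_2n$, with $C_2$ to be chosen, and define
\[
w(x,t):=m(x,S_\infty-2re_d)-2r\overline m_\mu-\mu t.
\]
This function solves the same equation as $u$ in $B_r\times(0,n)$. By Theorem~\ref{t.main} and a union bound, $|w-\xi\cdot x+\mu t|\leq C\Delta(n)$ there, outside an event of probability $C\exp(-c\log^2n)$.

Set $\psi:=\log(1+\exp(\langle x\rangle+C_1t-r/2))$. Then $|D\psi|\leq1$ and $|D\psi|+|D^2\psi|\leq CC_1^{-1}\partial_t\psi$. For large $C_1$, the functions $w\pm(C\Delta(n)+\psi)$ are therefore a supersolution and a subsolution. Now take $C_2$ large. Since $\psi\geq r/2$ on $\partial B_r$, these functions bound $u$ from above and below on the parabolic boundary, and hence inside. Finally, $\psi\leq1$ on $B_n\times[0,n]$. So $|u-\xi\cdot x+\mu t|\leq C\Delta(n)$ on this set, and we divide by $n$.
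\end{proof}

\section{An antisymmetric estimate for Green functions}\label{s.green}

This section is deterministic. We fix a realization of the coefficients and one of our targets $S$, and write $m=m(\cdot,S)$ and $U=\Rd\setminus S$.

\subsection{The linearized diffusion}
The linearization of~\eqref{e.metric} is $-\cL$, where
\[
\cL:=\tr(AD^2\,\cdot\,)-b\cdot D,\qquad b(x):=D_\xi H(Dm(x),x).
\]
The drift $b$ is bounded and continuous. Let $X$ be the diffusion with generator $\cL$, stopped at the time $\tau$ when it hits $S$. We write $\bP_x$ and $\bE_x$ for its law and expectation when it starts from $x$. Let $g(x,z)$ be its Green function, that is, the density of its expected occupation measure before $\tau$. For $k\geq0$, let $\tau_k$ be the hitting time of $\{m\leq k\}$, so that $\tau_0=\tau$.

\begin{lemma}\label{l.diffusion}
For $x\in\overline U$ and $k,r\geq0$,
\begin{align}
\bP_x\Big[\sup_{s}m(X_s)\geq m(x)+r\Big]&\leq e^{-cr},\label{e.up}\\
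\bP_x\Big[\tau_k+\sup_{s\leq\tau_k}|X_s-x|\geq r\Big]&\leq Ce^{-cr}\quad\mbox{if }r\geq C(m(x)-k).\label{e.far}
\end{align}
If $m$ oscillates by at most $j\geq1$ on a closed set $V\subseteq\overline U$, then
\begin{equation}\label{e.occ}
\int_Vg(x,z)\,dz\leq Cj\,\bP_x[X\mbox{ hits }V].
\end{equation}
\end{lemma}

\begin{proof}
Euler's identity for $H$ gives
\[
\cL m=-\mu-(p-1)H(Dm,x)\leq-\mu.
\]
Hence there is $\lambda>0$ such that $\cL f(m)\leq-\frac\mu2f'(m)$ whenever $|f''|\leq\lambda f'$.

The choice $f(s)=e^{\lambda s}$ gives~\eqref{e.up}, and also $\bE_x[e^{c\tau_k}]\leq e^{\lambda(m(x)-k)_+}$. For small $c_1$, the process moves less than $r/2$ in time $c_1r$, except with probability $Ce^{-cr}$. Together these give~\eqref{e.far}.

The choice $f'(s)=1/\cosh(\lambda(s-k))$ makes $f$ bounded. It shows that the expected time spent in $\{k\leq m\leq k+1\}$ is at most $C$, from any starting point. The strong Markov property now gives~\eqref{e.occ}.
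\end{proof}

In particular, $g(x,\cdot)$ has mass at most $C$ on every unit ball.

\subsection{Exchanging two paths}
For $n\geq1$, define
\[
\cW_n(x,y):=\iint_{|z-z'|\leq1}\Big(1+\frac{m(z)}n\Big)\big|g(x,z)g(y,z')-g(y,z)g(x,z')\big|\,dz\,dz'.
\]
If $m(x),m(y)\leq n$, the bound obtained by ignoring the cancellation is $Cn$. The next lemma does much better. Each time two independent paths pass near each other, they have a fixed chance of becoming exchangeable, after which they contribute nothing more.

\begin{lemma}\label{l.wedge}
Let $n\geq\ell\geq C$ be integers, and suppose $m(x),m(y)\leq n$. Let $\Sigma_1,\Sigma_2\subseteq\partial S$ be Borel sets, possibly empty, with $\dist(\Sigma_1,\Sigma_2)\geq\ell^2$. Then
\[
\cW_n(x,y)\leq C\ell^{d+1}\big(\bP_x[X_\tau\notin\Sigma_1]+\bP_y[X_\tau\notin\Sigma_2]\big)+Cne^{-c\ell}.
\]
\end{lemma}

\begin{proof}
Denote the two probabilities in the statement by $s_1$ and $s_2$.

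\emph{Step 1.} A monotone quantity. Let $\nu_x^k$ be the law of $X_{\tau_k}$ under $\bP_x$. Set
\[
\Gamma_k:=\nu_x^k\otimes\nu_y^k-\nu_y^k\otimes\nu_x^k,\qquad
\kappa_j(a,a'):=1-\tfrac12\big\|\nu_a^j\otimes\nu_{a'}^j-\nu_{a'}^j\otimes\nu_a^j\big\|\geq0.
\]
For $j\leq k$, the strong Markov property and the antisymmetry of $\Gamma_k$ give
\[
\Gamma_j=\frac12\int\big(\nu_a^j\otimes\nu_{a'}^j-\nu_{a'}^j\otimes\nu_a^j\big)\,\Gamma_k(da,da').
\]
Consequently
\begin{equation}\label{e.decrement}
\int\kappa_j\,d|\Gamma_k|\leq\|\Gamma_k\|-\|\Gamma_j\|.
\end{equation}
Thus $\|\Gamma_k\|$ is nondecreasing in $k$, and it is at most $2$. Since $\Sigma_1$ and $\Sigma_2$ are disjoint, $\Gamma_0(\Sigma_1\times\Sigma_2)\geq(1-s_1)(1-s_2)-s_1s_2$. As $\Gamma_0$ has total mass zero, it follows that
\begin{equation}\label{e.total}
2-\|\Gamma_0\|\leq2(s_1+s_2).
\end{equation}

\emph{Step 2.} The contribution of one layer. Let $k\geq\ell$ be an integer, put $j:=k-\ell$, and let
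\[
\Lambda_k:=\{k-2K-1\leq m\leq k-2K\}.
\]
If $z\in\Lambda_k$ and $|z-z'|\leq1$, then $m(z),m(z')<k$. The strong Markov property at $\tau_k$ gives, for almost every such pair,
\begin{equation}\label{e.repr}
g(x,z)g(y,z')-g(y,z)g(x,z')=\int g(a,z)g(a',z')\,\Gamma_k(da,da').
\end{equation}
We claim that, whenever $m(a),m(a')\leq k$,
\begin{equation}\label{e.claim}
\int_{\Lambda_k}\int_{B_1(z)}g(a,z)g(a',z')\,dz'\,dz\leq C\ell^d\kappa_j(a,a')+Ce^{-c\ell}.
\end{equation}

By~\eqref{e.up}, the process visits $\{m\geq k-5K\}$ after time $\tau_j$ with probability at most $Ce^{-c\ell}$. By~\eqref{e.far}, the same bound holds for the probability that, started from $a$, it leaves $B_{C\ell}(a)$ before $\tau_j$. Cover $\Lambda_k\cap B_{C\ell}(a)$ by at most $C\ell^d$ balls $B_1(z_i)$ with $z_i\in\Lambda_k$. Let $h_i(a)$ be the $\bP_a$-probability of hitting $\overline B_2(z_i)$ before $\tau_j$. By~\eqref{e.occ}, the left side of~\eqref{e.claim} is at most
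\[
C\sum_ih_i(a)h_i(a')+Ce^{-c\ell}.
\]

Since $\ell$ is large, $B_3(z_i)\subseteq\{m>j\}$. The Harnack inequality for $\cL$ in this ball gives $\nu_z^j\geq c\,\nu_{z_i}^j$ for all $z\in\overline B_2(z_i)$. Hence $\nu_a^j\geq c\,h_i(a)\nu_{z_i}^j$, and likewise for $a'$. Both $\nu_a^j\otimes\nu_{a'}^j$ and $\nu_{a'}^j\otimes\nu_a^j$ therefore dominate the same measure $c\,h_i(a)h_i(a')\,\nu_{z_i}^j\otimes\nu_{z_i}^j$. So $\kappa_j(a,a')\geq c\,h_i(a)h_i(a')$ for each $i$, which proves~\eqref{e.claim}.

\emph{Step 3.} Summation over the layers. By~\eqref{e.decrement}--\eqref{e.claim}, the part of $\cW_n$ with $z\in\Lambda_k$ for some $\ell\leq k\leq2n$ is at most
\[
C\ell^d\sum_{k=\ell}^{2n}\big(\|\Gamma_k\|-\|\Gamma_{k-\ell}\|\big)+Cne^{-c\ell}\leq C\ell^{d+1}(s_1+s_2)+Cne^{-c\ell}.
\]
By~\eqref{e.up} and~\eqref{e.occ}, a layer with $k>2n$ contributes at most $Cke^{-c(k-n)}$. These terms sum to at most $Ce^{-cn}$.

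\emph{Step 4.} The boundary layer. It remains to treat pairs $(z,z')$ with $m(z)\leq\ell$. For $i=1,2$, let
\[
V_i:=\{z\in\overline U:\ m(z)\leq2\ell,\ \dist(z,\Sigma_i)\geq\ell^2/3\}.
\]
Each remaining pair lies in $V_1\times V_1$ or in $V_2\times V_2$. By~\eqref{e.far}, a path started in $V_1$ ends outside $\Sigma_1$ with probability at least $\frac12$. Hence $\bP_x[X\mbox{ hits }V_1]\leq2s_1$. Estimating the two products separately, we find that the pairs in $V_1\times V_1$ contribute at most
\[
C\int_{V_1}g(x,z)\,dz\leq C\ell s_1.
\]
In the same way, the pairs in $V_2\times V_2$ contribute at most $C\ell s_2$.
\end{proof}

\section{Fluctuation estimates from symmetry}\label{s.symmetry}

\subsection{Differentiating along a symmetry}
We write $\cD$ for the Malliavin derivative with respect to $W$, and $\mathbb D^{1,2}$ for its domain~\cite{N}. The notation of Section~\ref{s.green} remains in force.

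\begin{lemma}\label{l.malliavin}
For each $x\in\overline U$, we have $m(x)\in\mathbb D^{1,2}$ and
\[
\cD m(x)=-\int_Ug(x,z)\,\mathsf a_z\,dz.
\]
Here $\mathsf a_z\in\fH$ is random, does not depend on $x$, is supported in $B_{1/2}(z)$, and satisfies $\|\mathsf a_z\|_{C^1}\leq C$.
\end{lemma}

\begin{proof}
Let $h\in\fH$ have norm one. A superscript $s$ will mean that $W$ is replaced by $W+sh$. Then $\|\eta^s-\eta\|_\infty\leq C|s|$. The derivative of $\cN^s[m](z)$ at $s=0$ equals $\langle\mathsf a_z,h\rangle_{\fH}$, where
\[
\mathsf a_z(y):=\int\zeta(z-y')\varphi(y'-y)\,D\Theta(Y(y'))^T\mathsf n(z)\,dy'.
\]
In this formula $\mathsf n(z)$ is the gradient at $v=\eta(z)$ of $v\mapsto-\tr(\mathsf A(v)D^2m(z))+\mathsf H(Dm(z),v)$. It is bounded by~\eqref{e.reg}, so $\mathsf a_z$ has the stated properties.

Let $\psi:=m^s-m$, with $s$ small. We have $\cN^s[m]=\mu+O(|s|)$, so~\eqref{e.scale} and comparison give $|\psi|\leq C|s|m$. Moreover $|\tr(AD^2\psi)|\leq C|D\psi|+C|s|$. Gradient estimates up to the boundary then give $|D\psi|+|\cL\psi|\leq C|s|(1+m)$.

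By~\eqref{e.reg}, $D^2m^s\to D^2m$ locally uniformly as $s\to0$. Subtracting the two equations, we get $s^{-1}\cL\psi(z)\to\langle\mathsf a_z,h\rangle_\fH$ for every $z$. It\^o's formula, Lemma~\ref{l.diffusion} and dominated convergence yield
\[
\frac{\psi(x)}s=-\int g(x,z)\frac{\cL\psi(z)}s\,dz\longrightarrow-\int g(x,z)\langle\mathsf a_z,h\rangle_\fH\,dz.
\]
Finally, $m(x)$ is bounded and is Lipschitz under shifts of $W$ by elements of $\fH$. Such a variable belongs to $\mathbb D^{1,2}$, and $\cD$ is given by its directional derivatives~\cite[Chapter 5]{B}.
\end{proof}

Let $\iota_s$, $s\in\R$, be one of the following groups of rigid motions, each of which preserves $S$:
\begin{enumerate}
\item[(a)] $S=S_\infty$, and $\iota_s$ is translation by $se$, for a unit vector $e\perp e_d$;
\item[(b)] $S=S_\varrho$, and $\iota_s$ is rotation by the angle $s/\varrho$ about the axis of the cylinder.
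\end{enumerate}
In case (a), let $n\geq1$ be arbitrary. In case (b), let $1\leq n\leq2\varrho$.

\begin{lemma}\label{l.identity}
For $f_1,f_2\in C^1(\R)$ and $x\in\overline U$,
\[
\Big|\frac d{ds}\E\big[f_1(m(x))f_2(m(\iota_sx))\big]\Big|\leq C\,\E\Big[\big|f_1'(m(x))f_2'(m(\iota_sx))\big|\,\cW_n(x,\iota_sx)\Big].
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} A Gaussian identity. Let $Q_s$ be the linear part of $\iota_s$. The maps $\cU_sh:=\Pi(Q_s)\,h\circ\iota_s^{-1}$ form an orthogonal group on $\fH$, with a skew-adjoint generator $J$. Let $\cT_s$ be the induced measure-preserving action on random variables, determined by $\cT_sW(h)=W(\cU_sh)$.

Suppose that $F,G\in\mathbb D^{1,2}$, that $\cD F$ takes values in the domain of $J$, and that $\E\|J\cD F\|^2<\infty$. We claim that
\begin{equation}\label{e.identity}
\frac d{ds}\E[G\,\cT_sF]=\E\,\langle\cD G,J\cD\cT_sF\rangle_\fH.
\end{equation}
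Write the chaos expansions $F=\sum_kI_k(\mathsf f_k)$ and $G=\sum_kI_k(\mathsf g_k)$, with symmetric kernels. Let $J_i$ denote $J$ acting on the $i$th variable. The hypothesis on $F$ says that $\sum_kk\,k!\,\|J_1\mathsf f_k\|^2<\infty$. Now
\[
\E[G\,\cT_sF]=\sum_kk!\,\langle\mathsf g_k,\cU_s^{\otimes k}\mathsf f_k\rangle.
\]
Differentiating the $k$th term inserts $J_1+\dots+J_k$. By symmetry of the kernels, the result is $k\,k!\,\langle\mathsf g_k,J_1\cU_s^{\otimes k}\mathsf f_k\rangle$. By the Cauchy-Schwarz inequality, these terms are summable uniformly in $s$. Their sum is the right side of~\eqref{e.identity}.

\emph{Step 2.} Application to $m$. Since $\varphi$ and $\zeta$ are radial, \eqref{e.iso} gives $\cT_s\eta(x)=\Pi(Q_s)^{-1}\eta(\iota_sx)$. Using~\eqref{e.iso} again, together with uniqueness, we get $\cT_sm(x)=m(\iota_sx)$.

The generator $J$ is a first-order differential operator. By the lower bound in~\eqref{e.reg}, its coefficients near $z$ are at most $C(1+m(z)/n)$. So $\|J\mathsf a_z\|\leq C(1+m(z)/n)$. Lemmas~\ref{l.diffusion} and~\ref{l.malliavin} then show that $\cD m(x)$ is in the domain of $J$, with a deterministic bound on $\|J\cD m(x)\|$. We may therefore apply~\eqref{e.identity} with $G=f_1(m(x))$ and $F=f_2(m(x))$.

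The kernel $\mathsf k(z,z'):=\langle\mathsf a_z,J\mathsf a_{z'}\rangle_\fH$ is antisymmetric and vanishes when $|z-z'|>1$. Hence
\[
\langle\cD m(x),J\cD m(y)\rangle_\fH=\frac12\iint\mathsf k(z,z')\big(g(x,z)g(y,z')-g(y,z)g(x,z')\big)\,dz\,dz'.
\]
The absolute value of this is at most $C\cW_n(x,y)$. The chain rule completes the proof.
\end{proof}

\subsection{Increments along a flat front}

\begin{proof}[Proof of Proposition~\ref{p.increments}]
We use case (a), with $0\leq x_d\leq2t$ and $n=\lceil2Kt\rceil$. Lemma~\ref{l.wedge} with $\Sigma_1=\Sigma_2=\emptyset$ gives $\cW_n(x,x+se)\leq C\ell^{d+1}$. For $\lambda\in\R$, let
\[
\Psi(s):=\E\exp\big(\lambda(m(x+se)-m(x))\big).
\]
By Lemma~\ref{l.identity}, $\Psi'\leq C\lambda^2\ell^{d+1}\Psi$. Thus $\Psi(s)\leq\exp(C\lambda^2\ell^{d+1}s)$ for $s\geq0$, and therefore
\[
\P\big[|m(x+se)-m(x)|>r\sqrt s\,\big]\leq2\exp(-cr^2\ell^{-d-1}).
\]
Take $r$ to be a small multiple of $\ell^d$. Since $d\geq2$, the right side is negligible. A union bound over lattice points and the Lipschitz estimate finish the proof.
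\end{proof}

\subsection{The sharp threshold inequality}

\begin{proof}[Proof of Proposition~\ref{p.threshold}]
Let $x:=te_d$ and $\varrho\in[R,2R]$. Let $\theta\in(-\pi,\pi]$ be the polar angle about the axis of $S_\varrho$, measured so that $\theta(x)=0$. With $X$ the diffusion for the target $S_\varrho$, set
\[
Z_\varrho:=\bE_x[\theta(X_\tau)^2].
\]

\emph{Step 1.} The derivative in the radius. We show that, in every realization, $\varrho\mapsto F_\varrho$ is Lipschitz and
\begin{equation}\label{e.radius}
-\frac{d}{d\varrho}F_\varrho\geq cZ_\varrho\quad\mbox{for almost every }\varrho.
\end{equation}
Let $\delta>0$ be small. A point $z\in\partial S_\varrho$ has squared distance $(\varrho-\delta)^2+2\varrho\delta(1-\cos\theta(z))$ from the axis of $S_{\varrho-\delta}$. Hence
\[
\delta(1-\cos\theta(z))\leq\dist(z,S_{\varrho-\delta})\leq2\delta.
\]
Let $\psi:=m(\cdot,S_{\varrho-\delta})-m(\cdot,S_\varrho)$. By~\eqref{e.reg} and comparison, $\psi\geq c\delta\theta^2$ on $\partial S_\varrho$, and $0\leq\psi\leq C\delta$ outside $S_\varrho$. Interpolating with the bound on second derivatives gives $|D\psi|\leq C\sqrt\delta$ there.

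It follows that $\tr(AD^2\psi)-b^\delta\cdot D\psi=0$, for a drift $b^\delta$ which converges uniformly to $b$ as $\delta\to0$. Thus $\psi(x)$ is at least $c\delta$ times the integral of $\theta^2$ against the exit law for the drift $b^\delta$. By Girsanov's theorem and $\bE_x\tau<\infty$, this exit law converges in total variation to the law of $X_\tau$. Dividing by $\delta$ gives~\eqref{e.radius}.

\emph{Step 2.} A variance bound. Let $r:=\ell^{d+3}R^{1/3}$. Let $f\in C^1(\R;[0,1])$ satisfy $0\leq f'\leq2/r$. We claim that
\begin{equation}\label{e.var}
\Var f(F_\varrho)\leq\frac{C\ell^{d+1}}r\,\E\Big[f'(F_\varrho)\big(R^{2/3}+R^{4/3}Z_\varrho\big)\Big]+\ep_0,
\end{equation}
where $\ep_0>0$ is negligible and does not depend on $f$ or $\varrho$.

We use case (b) with $n=\lceil R\rceil$, and write $m=m(\cdot,S_\varrho)$. By Lemma~\ref{l.local}, changing the noise outside $B_{R+1}(x)$ changes $m(x)$ by at most $Ce^{-cR}$. The same holds at the opposite point $\iota_{\pi\varrho}x$, and the two balls are disjoint. So the covariance of $f(m(x))$ and $f(m(\iota_{\pi\varrho}x))$ is negligible. Up to a negligible term, Lemma~\ref{l.identity} therefore gives
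\begin{equation}\label{e.around}
\Var f(F_\varrho)\leq C\int_0^{\pi\varrho}\E\big[f'(m(x))f'(m(\iota_sx))\,\cW_n(x,\iota_sx)\big]\,ds.
\end{equation}

For $s\leq C\ell^2$, we use the bound $\cW_n\leq C\ell^{d+1}$. For larger $s$, we apply Lemma~\ref{l.wedge} with
\[
\Sigma_1:=\{z\in\partial S_\varrho:\varrho|\theta(z)|<s/3\},\qquad\Sigma_2:=\iota_s\Sigma_1.
\]
These sets are at distance at least $cs$. Put $\beta_s:=\bP_x[\varrho|\theta(X_\tau)|\geq s/3]$. By rotation invariance, the pair $(m(\iota_sx),\bP_{\iota_sx}[X_\tau\notin\Sigma_2])$ has the same law as $(F_\varrho,\beta_s)$. In each of the two terms supplied by Lemma~\ref{l.wedge}, we bound the factor $f'$ at the other point by $2/r$. The integrand in~\eqref{e.around} is then at most
\[
C\ell^{d+1}r^{-1}\,\E[f'(F_\varrho)\beta_s]+Cne^{-c\ell}.
\]
Finally, $\ell^2\leq R^{2/3}$ and
\[
\int_0^\infty\beta_s\,ds=3\varrho\,\bE_x|\theta(X_\tau)|\leq C\big(R^{2/3}+R^{4/3}Z_\varrho\big).
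\]
This proves~\eqref{e.var}.

\emph{Step 3.} Iteration. For $i=0,\dots,\ell$, set
\[
\varrho_i:=R(1+i/\ell),\qquad a_i:=a+ir,\qquad\gamma_i:=\P[F_{\varrho_i}\leq a_i].
\]
These events increase with $i$. Fix $i<\ell$, and choose $f$ as in Step~2 with $f=0$ on $(-\infty,a_i]$ and $f=1$ on $[a_{i+1},\infty)$.

Let $\varrho\in[\varrho_i,\varrho_{i+1}]$. By monotonicity, $f(F_\varrho)=0$ on $\{F_{\varrho_i}\leq a_i\}$ and $f(F_\varrho)=1$ on $\{F_{\varrho_{i+1}}>a_{i+1}\}$. On both events $f'(F_\varrho)=0$. The remaining event has probability $\gamma_{i+1}-\gamma_i$. Hence
\[
\Var f(F_\varrho)\geq\gamma_i(1-\gamma_{i+1}),\qquad\E f'(F_\varrho)\leq\frac2r(\gamma_{i+1}-\gamma_i).
\]
Moreover, by~\eqref{e.radius},
\[
\int_{\varrho_i}^{\varrho_{i+1}}\E[f'(F_\varrho)Z_\varrho]\,d\varrho\leq C\,\E\big[f(F_{\varrho_i})-f(F_{\varrho_{i+1}})\big]\leq C(\gamma_{i+1}-\gamma_i).
\]
We now average~\eqref{e.var} over $[\varrho_i,\varrho_{i+1}]$, an interval of length $R/\ell$. For large $t$, the choice of $r$ gives
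\begin{align*}
\gamma_i(1-\gamma_{i+1})&\leq C\ell^{d+1}\Big(\frac{R^{2/3}}{r^2}+\frac{\ell R^{1/3}}r\Big)(\gamma_{i+1}-\gamma_i)+\ep_0\\
&\leq\tfrac18\gamma_{i+1}(1-\gamma_i)+\ep_0.
\end{align*}

Suppose that $\gamma_0(1-\gamma_\ell)\geq2\ep_0$. Then, for every $i$, the term $\ep_0$ can be absorbed on the left. The odds $\gamma_i/(1-\gamma_i)$ thus grow by a factor of at least $4$ at each step, and so $\gamma_0(1-\gamma_\ell)\leq4^{-\ell}$. In either case, $\gamma_0(1-\gamma_\ell)$ is negligible. Since $F_\infty\leq F_{2R}$, the proposition follows.
\end{proof}

\section{The cost of bending a front}\label{s.bending}

\begin{proof}[Proof of Proposition~\ref{p.bending}]
Recall that $R=t^{4/3}$. Set
\[
N:=\lceil t^{2/9}\rceil,\qquad T:=t/N,\qquad R_k:=R+kT,\qquad L:=\ell^{2d+1}.
\]
We write $y=(y',y_d)$ and $y'=(y_1,y'')$; there is no $y''$ if $d=2$. Let $\tilde W$ be a white noise, and mark with a tilde the objects built from it. In particular, $\tilde m$ is its solution for the target $S_\infty$, and $\tilde F_\infty=\tilde m(te_d)$.

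\emph{Step 1.} Construction of the coupling. For $0\leq k\leq N$, consider the slab
\[
P_k:=\{|y_1|<R,\ kT\leq y_d<(k+1)T\}.
\]
On it, define
\begin{gather*}
\Phi_k(y):=(\varrho\sin\theta,\ y'',\ \varrho\cos\theta-R),\\
\mbox{where}\quad\theta:=\frac{y_1}{R_k},\quad\varrho:=\big(R_k^2+2R_k(y_d-kT)\big)^{1/2}.
\end{gather*}
This map is injective. It preserves volume, because $\varrho\,d\varrho\,d\theta=dy_1\,dy_d$. Also
\begin{equation}\label{e.radial}
R+y_d-T^2/R\leq\varrho\leq R+y_d\quad\mbox{and}\quad R_k\leq\varrho<R_{k+1}.
\end{equation}
So the images $\Phi_k(P_k)$ are disjoint, and they avoid the interior of $S_R$. Let $Q(y)$ be the rotation of the $(x_1,x_d)$-plane which sends $e_d$ to $(\sin\theta,0,\cos\theta)$. Direct differentiation gives
\begin{equation}\label{e.strain}
|D\Phi_k-Q|\leq CT/R,\qquad|D^2\Phi_k|+|DQ|\leq C/R\quad\mbox{in }P_k.
\end{equation}

Let $W'$ be an independent white noise, and let $O$ be the complement of $\bigcup_k\Phi_k(P_k)$. For $h\in\fH$, define
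\[
W(h):=\sum_k\tilde W\big(\mathbf 1_{P_k}\Pi(Q)^{-1}\,h\circ\Phi_k\big)+W'(\mathbf 1_Oh).
\]
This is linear in $h$, Gaussian, and has variance $\|h\|^2$. Thus $W$ is a white noise. Let $M$ be its solution for the target $S_R$, and set $M_k:=M\circ\Phi_k$. Note that $F_R=M(te_d)=M_N(te_d)$.

\emph{Step 2.} The two media almost agree. Let
\[
P_k':=\{|y'|\leq\ell t,\ kT+2\leq y_d\leq(k+1)T-2\}.
\]
If $B_1(y)\subseteq P_k$, the vector $\Xi(y):=Y(\Phi_k(y))-\Pi(Q(y))\tilde Y(y)$ is the integral against $\tilde W(dz)$ of the kernel
\[
\varphi(\Phi_k(y)-\Phi_k(z))\,\Pi(Q(z))-\varphi(y-z)\,\Pi(Q(y)).
\]
By~\eqref{e.strain}, and because $\varphi$ is radial, this kernel is supported in $B_1(y)$ and bounded by $CT/R$. So $\Xi(y)$ is a centered Gaussian vector of variance at most $C(T/R)^2$. The same change of variables in the convolution with $\zeta$, together with~\eqref{e.iso}, gives
\[
\big|\eta(\Phi_k(y))-\Pi(Q(y))\tilde\eta(y)\big|\leq\frac{CT}R+C\int_{B_1(y)}|\Xi|\qquad\mbox{for }y\in P_k'.
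\]
By Jensen's inequality, the integral of $|\Xi|$ over a set of bounded volume has Gaussian tails on the scale $T/R$. We take a union bound over unit cubes. With high probability, the right side is at most $C\ell T/R$ for all $k$ and all $y\in P_k'$.

Since $DM$ and $D^2M$ are bounded, \eqref{e.strain} shows that
\[
DM_k=Q^T(DM)\circ\Phi_k+O(T/R),\qquad D^2M_k=Q^T\big((D^2M)\circ\Phi_k\big)Q+O(T/R).
\]
Using~\eqref{e.iso} once more, we obtain, with high probability,
\begin{equation}\label{e.almost}
\tilde\cN[M_k]\leq\mu+C\ell T/R\quad\mbox{in }P_k',\ \mbox{for every }k.
\end{equation}
From now on we assume~\eqref{e.almost}, as well as the conclusion of Proposition~\ref{p.increments} for $\tilde m$. The rest of the proof is deterministic. We estimate, by induction on $k$, the errors
\[
\cE_k:=\sup\big\{M_k(y)-\tilde m(y):\ y_d=kT+2,\ |y'|\leq(N-k)\ell T\big\}.
\]
The Lipschitz bound gives $\cE_0\leq C$ and $F_R-\tilde F_\infty\leq\cE_N+C$.

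\emph{Step 3.} Crossing one slab. Let $k<N$, and let $z$ be a point with $z_d=(k+1)T-L$ and $|z'|\leq(N-k-1)\ell T$. We claim that
\begin{equation}\label{e.cross}
M_k(z)-\tilde m(z)\leq\cE_k+C\ell^2T^2/R+3.
\end{equation}
We compare the two functions in the set
\[
V:=\{|y'-z'|<\ell T,\ kT+2<y_d<(k+1)T-2\}\subseteq P_k'.
\]
With $\delta:=C\ell T/R$, define
\[
v:=(1-\delta)M_k+\delta\min_{\overline V}M_k-\cE_k.
\]
By~\eqref{e.scale} and~\eqref{e.almost}, $\tilde\cN[v]\leq\mu$ in $V$. Moreover $0\leq M_k-\cE_k-v\leq C\delta\ell T$. Hence $v\leq\tilde m$ on the bottom of $V$. The Lipschitz bound along vertical segments then gives $v-\tilde m\leq CT$ in all of $\overline V$.

To apply Lemma~\ref{l.barrier}, we need a lower bound for $\tilde m$ on the rest of $\partial V$. Let $\alpha$ be the constant of that lemma. Proposition~\ref{p.increments} and Young's inequality give
\begin{equation}\label{e.cone}
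\tilde m(y)\geq\tilde m(z)-C\ell^{2d}-\frac\alpha4\langle y-z\rangle
\end{equation}
for all $y\in B_{t^2}$ with $y_d=z_d$. The right side is a strict subsolution. It is negative on $\partial B_{Ct}(z)$, whereas $\tilde m\geq0$. By comparison, \eqref{e.cone} holds throughout $B_{Ct}(z)\cap\{y_d\geq z_d\}$. By the Lipschitz bound, it also holds on the part of $\overline V$ below $z$, with an additional error $KT$.

On the top of $V$ we have $|y-z|\geq L-2$. On its lateral boundary we have $|y-z|\geq\ell T$. For large $t$, it follows that $\tilde m(y)-\tilde m(z)\geq-\frac\alpha2|y-z|$ on both parts. There, consequently,
\[
\exp\big(\alpha(\tilde m(y)-\tilde m(z))+\alpha^2|y-z|\big)\geq\exp\big(\alpha^2(L-2)/2\big)\geq CT\geq v(y)-\tilde m(y).
\]
Lemma~\ref{l.barrier} with $\lambda=1$ gives $v(z)\leq\tilde m(z)+3$. This proves~\eqref{e.cross}.

\emph{Step 4.} The slip between consecutive slabs. Let $y$ be one of the points in the definition of $\cE_{k+1}$. Define
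\[
z:=\Big(\frac{R_k}{R_{k+1}}y_1,\ y'',\ (k+1)T-L\Big).
\]
Step~3 applies to $z$. The points $\Phi_k(z)$ and $\Phi_{k+1}(y)$ have the same polar angle. By~\eqref{e.radial},
\[
M_{k+1}(y)\leq M_k(z)+C(L+T^2/R).
\]
In the flat medium, on the other hand, $y$ and $z$ are horizontally displaced by $|y_1-z_1|\leq\ell tT/R$. Proposition~\ref{p.increments} shows that this costs only about the square root of the displacement:
\[
\tilde m(z)\leq\tilde m(y)+CL+\ell^d(1+\ell tT/R)^{1/2}.
\]
Combining these bounds with~\eqref{e.cross}, we obtain
\[
\cE_{k+1}\leq\cE_k+C\Big(\frac{\ell^2T^2}R+\ell^{d+1}\Big(\frac{tT}R\Big)^{1/2}+L\Big).
\]
Both $T^2/R$ and $(tT/R)^{1/2}$ are at most $t^{2/9}$, and so is $L$ for large $t$. Summing over the $N\leq2t^{2/9}$ slabs gives $\cE_N\leq C\ell^{d+1}t^{4/9}$.
\end{proof}

\appendix
\section{Regularity and localization for the metric problem}\label{s.app}

\subsection{Well-posedness and regularity}
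We use two results of~\cite{AC}, Theorem~A.6 and Proposition~A.4. For every closed set $S$ which is a union of closed unit balls, \eqref{e.metric} has a unique nonnegative Lipschitz solution. Its Lipschitz constant is bounded independently of $S$ and of the realization. Furthermore, a Lipschitz subsolution which is nonpositive on $\partial S$ lies below every nonnegative supersolution.

Our targets are convex and uniformly smooth. By convexity, $c\dist(\cdot,S)$ is a subsolution for small $c$. Since $H(Dm,x)$ is bounded, the $W^{2,q}$ and Schauder estimates~\cite{GT} apply up to the boundary. Hence, uniformly in the target and the realization,
\begin{equation}\label{e.reg}
c\dist(\cdot,S)\leq m,\qquad|Dm|\leq K,\qquad\|D^2m\|_{C^{1/2}(\Rd\setminus S)}\leq C.
\end{equation}

\subsection{A barrier}
The next lemma combines the convex reparametrization used in~\cite[Section 3.1]{AC} with a spatial weight.

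\begin{lemma}\label{l.barrier}
The following holds for every sufficiently small $\alpha>0$. Let $V$ be bounded and open, and let $x\in V$ and $\lambda>0$. Let $v,w\in C^2(V)\cap C(\overline V)$ satisfy $\cN[v]\leq\mu\leq\cN[w]$ and $|Dw|\leq K$ in $V$. Suppose that
\[
v(y)-w(y)\leq\lambda\exp\big(\alpha(w(y)-w(x))+\alpha^2|y-x|\big)\quad\mbox{for }y\in\partial V.
\]
Then $v(x)\leq w(x)+3\lambda$.
\end{lemma}

\begin{proof}
Set $\phi:=\lambda\exp(\alpha(w-w(x))+\alpha^2\langle\cdot-x\rangle)$, $\hat w:=w+\phi$ and $\beta:=\alpha\phi$. Then
\[
D\hat w=(1+\beta)Dw+O(\alpha\beta),\qquad D^2\hat w=(1+\beta)D^2w+O(\alpha\beta).
\]
By homogeneity,
\[
H(D\hat w,\cdot)\geq(1+\beta)H\Big(\frac{D\hat w}{1+\beta},\cdot\Big)\geq(1+\beta)H(Dw,\cdot)-C\alpha\beta.
\]
Therefore $\cN[\hat w]\geq(1+\beta)\mu-C\alpha\beta>\mu$ when $\alpha$ is small. So $v-\hat w$ has no interior maximum. It is nonpositive on $\partial V$, and hence at $x$, where $\phi\leq3\lambda$.
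\end{proof}

We fix such an $\alpha$, small enough also that $\cN[-\frac\alpha4\langle\cdot-z\rangle]<\mu$ for every $z$.

\begin{lemma}\label{l.local}
Let $x\notin S$ and $r\geq1+\dist(x,S)$. Let $m_1,m_2$ be nonnegative $K$-Lipschitz functions which solve $\cN[m_i]=\mu$ in $B_r(x)\setminus S$. If $m_1(x),m_2(x)\leq\alpha r/2$, then
\[
m_1(x)-m_2(x)\leq\sup_{\partial S\cap\overline B_r(x)}(m_1-m_2)+Ce^{-cr}.
\]
\end{lemma}

\begin{proof}
Let $w:=m_2$, and let $v$ be $m_1$ minus the supremum. Then $v\leq w$ on $\partial S\cap\overline B_r(x)$. On $\partial B_r(x)$, we have $v-w\leq Cr$ and $w-w(x)\geq-\alpha r/2$. Apply Lemma~\ref{l.barrier} in $B_r(x)\setminus S$ with $\lambda=Cre^{-\alpha^2r/2}$.
\end{proof}

\end{document}
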